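\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sgn}{{\rm sgn}}

\begin{document}

\title[Real places and the realization of spaces of orderings]{Real places, the realization of spaces of orderings, and Lam's Open Problem B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every space of orderings with a Hausdorff P-structure, Marshall's abstract version of the space of real places, has an elementary extension that comes from a preordered field and its real places. This gives a finite and complete set of axioms for the first-order reduced theory of quadratic forms with real places. As a consequence, Lam's Open Problem B and Milnor's conjecture for the graded Witt ring have a positive answer for all such spaces, of any stability index. This includes the spaces of orderings of all skew fields and of all noncommutative domains.
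\end{abstract}

\maketitle

\section{Introduction and notation}

Spaces of orderings are Marshall's axiomatic setting for the reduced theory of quadratic forms. A basic question about the axioms is how much of the theory of fields they capture. We show that, once real places are taken into account, they capture everything that is first-order. Our terminology is that of \cite{M2} and \cite{GM}.

In a space of orderings $(X,G)$ we regard $G$ as a group of functions $X\to\{\pm1\}$, and $X$ as a closed subset of the character group $\chi(G)$. We write $H(a)=\{x\in X: a(x)=1\}$ for the Harrison sets, $D(a,b)$ for the value set of a binary form, and $I(X,G)$ for the fundamental ideal of the Witt ring. A subspace is an intersection of Harrison sets. The subspace generated by $l$ points has at most $2^{l-1}$ points. A finite space is the direct sum of its connected components, and a component with more than one point is a proper group extension \cite[Theorem 4.2.2]{M2}.

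The space $(X,G)$ is determined by the group $G$, the element $-1$ and the relation $c\in D(a,b)$. The structures so obtained form an elementary class \cite{DM1}, so we may speak of elementary extensions and ultrapowers of spaces of orderings.

The space of orderings of a field $k$ is denoted by $(X_k,G_k)$. Its subspaces are the spaces $(X_T,G_T)$, where $T$ is a preordering of $k$ and $G_T=k^*/T^*$. As in \cite{GJ}, we call a space \emph{realizable} if it is isomorphic to one of these. Finite spaces are realizable \cite{Br,C2}, and so are SAP spaces \cite{C1} and direct limits of finite spaces \cite{KMS,AM}. Each of these results starts from an explicit description of the space.

The main test for the axioms has been Marshall's signature conjecture, also called Lam's Open Problem B \cite{L1}, \cite[Question 3]{M3}. It asks whether, for every form $\phi$,
\begin{equation}\label{lamB}
\sgn_x\phi\equiv 0 \bmod 2^n \text{ for all } x\in X \quad\Longrightarrow\quad \phi\in I^n(X,G).
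\end{equation}
This holds for spaces of stability index at most $3$ and for profinite spaces; see \cite{GJ}. For fields it was deduced by Dickmann and Miraglia \cite{DM2,DM3} from the work of Voevodsky and of Orlov, Vishik and Voevodsky \cite{OVV}. That work rests on algebraic geometry and has no abstract or noncommutative counterpart. G\l adki and Marshall \cite{GM} proposed to look for counterexamples among quotients of known spaces, and showed that the quotients of finite index of the space of $\Q(x)$ provide none.

A field carries one piece of structure that the axioms do not mention. Every $\sigma\in X_k$ has a real place $\lambda_\sigma:k\to\R\cup\{\infty\}$, and $\lambda_\sigma(f)$ depends continuously on $\sigma$ \cite{L2}. Marshall \cite{M1} axiomatized the relation $\lambda_\sigma=\lambda_\tau$ as follows. A \emph{P-structure} on $(X,G)$ is an equivalence relation $\approx$ on $X$ such that
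\begin{enumerate}
\item[(P1)] if $x\approx y\approx z$, then $xyz\in X$ and $xyz\approx x$;
\item[(P2)] if $x_1,\dots,x_4\in X$ and $x_1x_2x_3x_4=1$, then $x_1\approx x_j$ for some $j\ne1$.
\end{enumerate}
It is \emph{Hausdorff} if it is closed in $X\times X$, or equivalently if $X/{\approx}$ is Hausdorff. We call a space of orderings with a P-structure a \emph{P-space}. Real places make every realizable space into a Hausdorff P-space (see Example \ref{domains}). P-structures and their relation to the realization problem were studied further in \cite{GoM} and \cite{Go}. We record a Hausdorff P-structure by a relation on $G$:
$$a\perp b \iff \text{no point of } H(a) \text{ is equivalent to a point of } H(b).$$

Our main result, Theorem \ref{main}, states that \emph{for every Hausdorff P-space the structure $(G,\perp)$ is an elementary substructure of $(G_T,\perp)$ for some preordered field $(K,T)$, where $X_T$ carries the P-structure given by real places.} The field $K$ is purely transcendental over $\Q$. We adjoin one variable at a time, and assign signs to the irreducible polynomials in order of increasing degree, as in the proof of Milnor's exact sequence \cite{Mi}.

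Section 2 contains a local-global principle for prescribing signs on closed sets, and a list of four first-order axioms for the relation $\perp$. In Section 3 we show that, on a finite space, the possible signs of the next irreducible polynomial are described by conditions at individual points. This is the heart of the proof. In Section 4 we combine the two and obtain the realization theorem. In Section 5 we deduce (\ref{lamB}) and Milnor's conjecture for all Hausdorff P-spaces, and in particular for skew fields and noncommutative domains. The valuation theory that we need is collected in an appendix.

There are two limits to these results. We realize an elementary extension of the given space, and not the space itself. Also, we do not decide (\ref{lamB}) for spaces of orderings without a Hausdorff P-structure.

\section{P-structures and separation}

A subspace of a P-space is again a P-space. Applying (P2) to $x_3$ and to $x_4$, we see that
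\begin{equation}\label{pairs}
x_1x_2x_3x_4=1 \text{ and } x_1\approx x_2 \quad\Longrightarrow\quad x_3\approx x_4 .
\end{equation}

A \emph{local translation} is a character $\delta\neq1$ of $G$ such that $x\delta\in X$ and $x\delta\approx x$ for all $x\in X$. Once $\delta$ is fixed, we call $g\in G$ \emph{even} if $\delta(g)=1$, and \emph{odd} otherwise. If $a$ is odd, the subspace $H(a)$ contains exactly one point of each pair $\{x,x\delta\}$, and we call it a \emph{half} of $X$. An element of $G$ that equals $1$ on $H(a)$ is then either $1$ or $a$. The \emph{retraction} $r:X\to H(a)$, defined by $r(x)\in\{x,x\delta\}$, is a morphism. It satisfies $r(x)\approx x$, and $g\circ r=g$ for even $g$.

\begin{lemma}\label{finite}
A finite P-space $Y$ with more than one point either has a local translation, or is the direct sum of two nonempty subspaces that are unions of classes.
\end{lemma}

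\begin{proof}
If $Y$ is a single class, take $\delta=xy$ with $x\ne y$. Assume that there are at least two classes. If all connected components are singletons, any class splits off as a direct summand.

Otherwise let $C$ be a component with more than one point, and let $x\in C$. Then $x$ lies in a four-element fan, so $x\approx x'$ for some $x'\in C$ with $x'\neq x$. Any further $y\approx x$ lies in the fan $\{x,x',y,xx'y\}$, and hence in $C$. So $C$ is a union of classes, and we may assume $C=Y$.

Then $Y\eta=Y$ for some character $\eta\ne1$. Suppose that $\eta$ is not local, and choose $x$ with $x\not\approx x\eta$, and $x'$ as above. By (P2) and (\ref{pairs}), applied to $x,x\eta,y,y\eta$, every $y$ is equivalent to $x$ or to $x\eta$. Also $x'\eta\approx x\eta$. By (P1), $xx'=(x\eta)(x'\eta)$ is a local translation.
\end{proof}

We say that $d\in G$ \emph{separates} $A$ from $B$ if $d=1$ on $A$ and $d=-1$ on $B$. The next result is a uniform version of Br\"ocker's separation theorem \cite[Chapter IV]{ABR}.

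\begin{theorem}\label{sep}
For every $s$ there is an integer $N(s)$ with the following property. Let $A$ and $B$ be Boolean combinations of $H(a_1),\dots,H(a_s)$ in a space of orderings. If $A\cap Y$ and $B\cap Y$ can be separated for every subspace $Y$ with $|Y|\le N(s)$, then $A$ and $B$ can be separated.
\end{theorem}

\begin{proof}
An element equals $1$ on $H(b_1)\cap\dots\cap H(b_s)$ if and only if it is represented by $(1,b_1)\otimes\dots\otimes(1,b_s)$ \cite[Section 2.4]{M2}. So separability, in $X$ or in any subspace, means that finitely many forms have a common value. By the extended isotropy theorem \cite{M1}, forms with no common value on $X$ have no common value on some finite subspace. The existence of a common value is a positive primitive formula, and only finitely many formulas occur for given $s$. By a lemma of Marshall \cite[Lemma 4]{AT}, a positive primitive formula that fails on a finite subspace fails on one whose size is bounded in terms of the numbers of its quantifiers and parameters.
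\end{proof}

In the next two lemmas $(X,G)$ is a Hausdorff P-space. The \emph{saturation} of a subset is the union of the classes that meet it. The saturation of a closed set is closed.

\begin{lemma}\label{urysohn}
Closed sets $A,B$ with disjoint saturations can be separated.
\end{lemma}

\begin{proof}
Urysohn's lemma for $X/{\approx}$ gives a continuous $f:X\to\R$ that is constant on classes, with $f=1$ on $A$ and $f=-1$ on $B$. Choose clopen sets with $A\subseteq A'\subseteq\{f>0\}$ and $B\subseteq B'\subseteq\{f<0\}$. On a finite subspace $Y$, every function $Y\to\{\pm1\}$ that is constant on classes belongs to $G|_Y$, by Lemma \ref{finite} and induction. So Theorem \ref{sep} applies to $A'$ and $B'$.
\end{proof}

\begin{lemma}\label{lgp}
For all $m,s$ there is an integer $N(m,s)\ge1$, independent of $(X,G)$, with the following property. For $1\le j\le m$ let $Z_j$ be a closed union of classes, let $C_j$ be a Boolean combination of $H(a_1),\dots,H(a_s)$, and let $\epsilon_j=\pm1$. Consider the conditions
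$$d(x)=\epsilon_j \qquad (1\le j\le m,\ x\in Z_j\cap C_j).$$
If any $N(m,s)$ of them are satisfied by some $d\in G$, then all of them are satisfied by some $d\in G$.
\end{lemma}

\begin{proof}
Put $N(m,s)=2N(m+s)+1$. Let $j_1,\dots,j_l$ be a sequence with $l\le N(m,s)$ and $\epsilon_{j_1}\cdots\epsilon_{j_l}=-1$. By hypothesis the compact set $\prod_i(Z_{j_i}\cap C_{j_i})$ does not meet the closed subset of $X^l$ defined by $x_1\cdots x_l=1$. There are finitely many such sequences, so this remains true when each $Z_j$ is replaced by a small enough neighbourhood. By Lemma \ref{urysohn} we may take these neighbourhoods to be Harrison sets $H(b_j)$.

By linear algebra over $\Z/2\Z$, the conditions $d=\epsilon_j$ on $H(b_j)\cap C_j$ can now be satisfied on every subspace with at most $N(m+s)$ points. Apply Theorem \ref{sep}.
\end{proof}

We now describe the relation $\perp$. The axioms resemble those for a proximity space.
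\begin{enumerate}
\item[(A1)] The relation $\perp$ is symmetric, and $1\perp-1$. If $a\perp b$, then $H(a)\cap H(b)=\emptyset$, and $a'\perp b$ whenever $H(a')\subseteq H(a)$.
\item[(A2)] If $a\perp b$, then $a\perp c$ and $-c\perp b$ for some $c$.
\item[(A3)] If $a_1\perp b_1$ and $a_2\perp b_2$, then $a\perp b$ for some $a,b$ with $H(a)\supseteq H(a_1)\cap H(a_2)$ and $H(b)\supseteq H(b_1)\cup H(b_2)$.
\item[(A4)] If $X$ is the disjoint union of $H(a_1),H(a_2),H(a_3)$, then there are $b_i\perp a_i$ with $X=H(b_1)\cup H(b_2)\cup H(b_3)$.
\end{enumerate}
These are first-order statements. Indeed, the conditions on Harrison sets are built from inclusions $H(a)\cap H(b)\subseteq H(c)$, and such an inclusion says that $(1,a,b,ab)$ represents $c$.

\begin{theorem}\label{axioms}
On any space of orderings, the passage from $\approx$ to $\perp$ is a bijection from the Hausdorff P-structures to the relations that satisfy {\rm (A1)--(A4)}. Its inverse is given by
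\begin{equation}\label{inverse}
x\not\approx y \iff a(x)=b(y)=1 \text{ for some } a\perp b .
\end{equation}
\end{theorem}

\begin{proof}
We use the following property:
\begin{enumerate}
\item[$(*)$] if $A,B$ are closed and no point of $A$ is equivalent to a point of $B$, then $A\subseteq H(a)$ and $B\subseteq H(b)$ for some $a\perp b$.
\end{enumerate}

Let $\approx$ be a Hausdorff P-structure. To get $(*)$, let $a$ separate $A$ from the saturation of $B$, and let $b$ separate $B$ from the saturation of $H(a)$. This gives (A3) and (\ref{inverse}). Axiom (A1) is clear. For (A2), let $c$ separate the saturation of $H(b)$ from that of $H(a)$. In (A4) there are no three equivalent points $x_i\in H(a_i)$, since $x_1x_2x_3$ would lie in all three sets. So the complements of the images of the $H(a_i)$ form an open cover of $X/{\approx}$. Shrink it to a closed cover and apply $(*)$ and (A1).

Conversely, let $\perp$ satisfy the axioms, and define $\approx$ by (\ref{inverse}). By (A1) and (A2) it is a closed equivalence relation. Compactness and (A3) give $(*)$, first when $A$ is a point and then in general. By $(*)$ and (A1), $\perp$ is the relation associated to $\approx$. Property (P2) follows from $(*)$ with $A=\{x_1\}$ and $B=\{x_2,x_3,x_4\}$.

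By (\ref{inverse}) every class $C$ is a subspace, and for (P1) it suffices to show that $C$ is a fan. If it is not, then by \cite[Theorem 3.1.2]{M2} there are $a,b$ with $1\in D(a,b)$ on $C$ such that $H(-a)$, $H(-b)$ and $H(ab)$ all meet $C$. After multiplying $a$ and $b$ by elements that equal $1$ on $C$, we have $1\in D(a,b)$ on $X$ \cite[Section 2.4]{M2}. The three sets then partition $X$, and (A4) fails.
\end{proof}

\section{Representations of finite spaces in $F(t)$}

A \emph{representation} of a P-space $(Y,G_Y)$ in a field $k$ is a morphism $\pi:Y\to X_k$ such that $\lambda_{\pi(x)}=\lambda_{\pi(y)}$ whenever $x\approx y$. It need not be injective. For $f\in k^*$ we write $f^\pi\in G_Y$ for the function that sends $y$ to the sign of $f$ at $\pi(y)$. We call $f$ even or odd if $f^\pi$ is. Two representations \emph{agree} on $f$ if they give the same function.

Representations can be restricted to subspaces and to subfields, composed with retractions, and put together over a direct sum as in Lemma \ref{finite}. \emph{In this section $Y$ is finite.} Its representations in $k$ then form a closed subset of the compact space $X_k^Y$.

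Let $v$ be a valuation on $k$, and let $B\subseteq k^*$ be a set whose values form a basis of the value group modulo $2$. By the Baer--Krull theorem \cite{L2}, an ordering compatible with $v$ is given by an ordering of the residue field and arbitrary signs on $B$. Its real place factors through the residue field. So a representation in the residue field and a map $B\to G_Y$ determine a representation in $k$. We call this \emph{lifting along} $v$. Conversely, a representation whose orderings are all compatible with $v$ induces one in the residue field.

The first lemma is a version of the usual construction of a valuation from rigid elements.

\begin{lemma}\label{valuation}
Let $\pi$ be a representation of $Y$ in $k$, and let $\delta$ be a local translation. There is a valuation on $k$ that is compatible with every $\pi(y)$ and whose units are even.
\end{lemma}

\begin{proof}
We may assume that there are odd elements. Write $\lambda_y$ for $\lambda_{\pi(y)}$. If $a$ is odd, then $\lambda_y(a)\in\{0,\infty\}$, because $\lambda_y=\lambda_{y\delta}$. The element $1+a$ is even in the first case and odd in the second, so the case does not depend on $y$. Call $a$ \emph{small} if it is odd and $\lambda_y(a)=0$.

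Let $\mathfrak m$ be the set of differences of small elements. For each $y$,
$$\mathfrak m=\{f\in k: |f|\le|a| \text{ at } \pi(y) \text{ for some small } a\}.$$
The inclusion $\subseteq$ is clear. If $|f|\le|a|$, then $3+f/a$ is positive at $y$ and at $y\delta$, so $3a+f$ is small and $f=(3a+f)-3a\in\mathfrak m$.

Thus $\mathfrak m$ is a proper ideal in the valuation ring of each $\lambda_y$. Suppose that $f^2\le|a|$ with $a$ small, and that $f\notin\mathfrak m$. Then $\lambda_y(f)=\lambda_y(a/f)=0$ and $f$ is even. So $a/f$ is small and $|f|\le|a/f|$, a contradiction. Hence $\mathfrak m$ is radical, and therefore prime. The localization at $\mathfrak m$ is the valuation ring with maximal ideal $\mathfrak m$, so it does not depend on $y$. No odd element is a unit of it.
\end{proof}

\begin{lemma}\label{start}
Let $a,b\in G_Y$ with $1\in D(a,b)$. Every representation of $Y$ in a field $F$ extends to a representation $\pi$ in $F(t)$ with $t^\pi=a$ and $(1-t)^\pi=b$. If $-a\perp-b$, we may also require $(1+t)^\pi=1$.
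\end{lemma}

\begin{proof}
If $b=1$ or $a=1$, lift along the $t$-adic or the $(1-t)$-adic valuation, respectively. This covers the case $|Y|=1$. By induction and Lemma \ref{finite} we may assume that $a,b\ne1$ and that $Y$ has a local translation.

If $a$ or $b$ is odd, then $b=-a$, since $b=1$ on $H(-a)$ and $a=1$ on $H(-b)$. In this case $-a\perp-b$ fails, and we lift along the $1/t$-adic valuation.

If both are even, take $v$ on $F$ as in Lemma \ref{valuation}, with residue field $F_v$. The induced representation in $F_v$ factors through the retraction onto a half of $Y$. Extend it to $F_v(t)$ on this half by induction, and compose with the retraction. Then lift along the Gauss extension of $v$ to $F(t)$, which has the value group of $v$ and residue field $F_v(t)$.
\end{proof}

For the rest of the section we fix the following data: a formally real field $F$, an integer $n\ge1$, a set $S$ of monic irreducible polynomials in $F[t]$ of degree at most $n$ that contains all those of degree less than $n$, and a monic irreducible $p\notin S$ of degree $n$.

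Put $K=F(t)$, and let $M$ be the subgroup of $K^*$ generated by $F^*$ and $S$. It contains every nonzero polynomial of degree less than $n$. So it maps onto the multiplicative group of $E=F[t]/(p)$. Let $M_1$ be the kernel of this map.

\begin{lemma}[Thom]\label{thom}
Let $t_1,t_2$ be elements of a real closed extension of $F$ that are transcendental over $F$, and suppose that $h(t_1)h(t_2)>0$ for all $h\in M$. On the interval between $t_1$ and $t_2$, the polynomials in $S\cup\{p\}$ are strictly monotone, and those in $S$ have no zeros.
\end{lemma}

\begin{proof}
Use induction on the degree. The derivative of each of these polynomials is a nonzero constant times a product of elements of $S$ of lower degree.
\end{proof}

In particular, suppose that two orderings of $K$ agree on $M$ and differ on $p$. Embed them over $F$ in one real closed field. Each $h\in M$ then has the sign of $h(\theta)$ for a root $\theta$ of $p$. So every element of $M_1$ is positive in both orderings.

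\begin{theorem}\label{mixing}
Let $\pi_1,\dots,\pi_l$ be representations of $Y$ in $K$ that agree on $M$, and put $d_i=p^{\pi_i}$. Let $d\in G_Y$ be such that $d(y)\in\{d_1(y),\dots,d_l(y)\}$ for every $y\in Y$. Then there is a representation $\pi$ that agrees with the $\pi_i$ on $M$ and has $p^\pi=d$.
\end{theorem}

\begin{proof}
We use induction on $|Y|$, for all choices of $F,S,p$ at once. We may assume that the $d_i$ are not all equal. Let $Y_0$ be the set of points at which all elements of $M_1$ are positive. By the observation above, $Y_0\neq\emptyset$, and outside $Y_0$ the sign of $p$ is determined by the signs on $M$.

\smallskip
Case 1: $Y_0=Y$. The signs on $M$ define a homomorphism $E^*\to G_Y$. Represent the elements of $E$ by polynomials $g$ of degree less than $n$. These are closed under addition, so every $y$ defines an ordering of $E$. The value of its real place at $g$ is determined by the signs of the $g-q$, $q\in\Q$, so it equals $\lambda_{\pi_1(y)}(g)$. We therefore have a representation in $E$. Lift it along the $p$-adic valuation, sending $p$ to $d$.

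\smallskip
From now on $Y_0\ne Y$, so $|Y|>1$. By induction and Lemma \ref{finite} we may assume that $Y$ has a local translation $\delta$.

\smallskip
Case 2: every element of $M$ is even. Take $y\notin Y_0$. The signs on $M$ at $y$ and at $y\delta$ coincide, and hence so do the signs of $p$. So $d$ is even. Apply the induction hypothesis to a half of $Y$, and compose with the retraction.

\smallskip
Case 3: some $h\in M_1$ is odd. The elements $dd_1$ and $d_id_1$ equal $1$ on the half $H(-h)$, so they lie in $\{1,-h\}$. Since the $d_i$ are not all equal, $d$ is one of them.

\smallskip
Case 4: every element of $M_1$ is even. We shall pass to a residue field in which Case 1 or Case 2 applies. We use the notation of the appendix.

\smallskip
\emph{Step 1: a common valuation on $F$.} Lemma \ref{valuation} gives a valuation on $K$ for each $\pi_i$. The restrictions of these valuations to $F$ are compatible with a common ordering, so they are comparable. Let $v$ be the coarsest restriction, and let it come from the index $i_0$.

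Let $w_i$ be the valuation whose ring is generated by the $i$-th valuation ring and the ring of $v$. This ring is a localization of the $i$-th ring at units of $v$, so $w_i$ extends $v$. The valuation $w_i$ is compatible with every $\pi_i(y)$, and the units of $w_{i_0}$ are even. Let $\Gamma$ be the divisible hull of $vF^*$.

Ordered fields with a compatible valuation can be amalgamated, by quantifier elimination for real closed valued fields \cite{CD}. So for each $y$ there are a real closed field $\Omega_y\supseteq F$, a compatible valuation $\nu$ on it, and elements $t_1,\dots,t_l\in\Omega_y$, such that $f\mapsto f(t_i)$ embeds $(K,\pi_i(y),w_i)$ in $\Omega_y$ as an ordered valued field.

\smallskip
\emph{Step 2: a common valuation on $K$.} Fix a point $x$ at which the $d_i$ are not all equal, and work in $\Omega_x$. By Lemma \ref{thom}, $p$ has exactly one root $\theta$ in the interval spanned by the $t_i$. Put $\rho_i=\nu(t_i-\theta)$. Renumber so that $\rho:=\rho_1$ is the largest of the $\rho_i$ and $\theta$ lies between $t_1$ and $t_2$. Let $\mu$ be the restriction to $K$ of $\nu_{\theta,\rho}=\nu_{t_1,\rho}$.

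For $f\in S$, the element $|f(\theta)|$ lies between $|f(t_1)|$ and $|f(t_2)|$. Choose $i\in\{1,2\}$ with $|f(t_i)|\le|f(\theta)|$. By Lemma \ref{gauss},
$$\nu f(\theta)=\nu_{\theta,\rho_i}(f)\le\mu(f)\le\nu f(\theta).$$
Hence
\begin{equation}\label{onS}
\mu(h)=\nu h(\theta)\quad(h\in M),\qquad \min(w_1(f),w_2(f))\le\mu(f)\quad(f\in S).
\end{equation}
Lemma \ref{gauss}(iii) also gives $w_i(p)=\nu_{\theta,\rho_i}(p)$. So, according as $\rho_i=\rho$ or $\rho_i<\rho$, each index $i$ is of one of two types:
\begin{enumerate}
\item[(I)] $w_i\ge\mu$ on $F[t]$, with equality for $p$ and for polynomials with no root in $\Delta(\theta,\rho)$;
\item[(II)] $w_i(p)<\mu(p)$.
\end{enumerate}
The index $1$ is of type (I).

Some $f\in S$ has a root in $\Delta(\theta,\rho)$. Otherwise $h(t_1)/h(\theta)$ would have residue $1$ for every $h\in M$. Every element of $M_1$ would then have residue $1$ under $w_1$, and we would have $Y_0=Y$.

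For such an $f$, the minimum that defines $\nu_{\theta,\rho}(f)$ is attained at some $j\ge1$, and by (\ref{onS}) also at $j=0$. Since $\theta$ is algebraic over $F$, it follows that $\rho\in\Gamma$ and $\mu(K^*)\subseteq\Gamma$. So the formula
\begin{equation}\label{intrinsic}
\mu(f)=\min_j\big(w_1(f^{(j)})+j\rho\big)=\nu_{t_1,\rho}(f)
\end{equation}
holds in every $\Omega_y$, as do the above inequalities between $\mu$ and the $w_i$. By Lemma \ref{gauss}(ii), whether a polynomial over $F$ has a root in $\Delta(t_1,\rho)$ does not depend on $y$.

Finally, \emph{every $\mu$-unit $h\in M$ is even}. To see this, choose $g$ of degree less than $n$ with $h/g\in M_1$. By (\ref{onS}), $g(\theta)$ is a unit. It is algebraic over $F$, so $c^{-1}<|g(\theta)|<c$ for some $v$-unit $c\in F$. The polynomials $g\pm c$ and $g\pm c^{-1}$ lie in $M$, so the same inequalities hold for $g(t_{i_0})$. Thus $g$ is a $w_{i_0}$-unit, and both $g$ and $h/g$ are even.

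\smallskip
\emph{Step 3: the residue field.} Let $\varphi\in S$ have least degree $m$ among the elements of $S$ with a root in $\Delta(\theta,\rho)$. No nonzero polynomial over $F$ of lower degree has a root there. So Lemma \ref{maclane} applies, and we use its notation $V,R,e,k,z$. Since $V\subseteq M$ and $\varphi\in M$, we have $\mu(M)=\mu(K^*)$.

Let $\overline M\subseteq k(z)^*$ be the group of residues of the $\mu$-units in $M$, and put $\bar n=n/(em)$. By Lemma \ref{maclane}(iii), $\overline M$ is generated by $k^*$, $z$ and the polynomials $\bar f$ for $f\in S$. These have degree at most $\bar n$, and equality forces $j=0$ there. By Lemma \ref{maclane}(iv), every nonzero polynomial of degree less than $\bar n$ is the residue of an element of $M\cap R$.

Let $\overline S$ consist of $z$, the irreducible $\bar f$ with $f\in S$, and all monic irreducibles of degree less than $\bar n$. Then $\overline M$ is generated by $k^*\cup\overline S$, and each of these generators is the residue of an element of $M\cap R$.

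We claim that $\bar p\notin\overline M$. Otherwise $\mu(pf_2-f_1)>\mu(f_1)$ for some polynomials $f_1,f_2\in M$. Evaluating at $\theta$ gives $\nu f_1(\theta)>\mu(f_1)$, against (\ref{onS}).

It follows that $\bar p$ is irreducible of degree $\bar n$, and that $p=gu$, where $g\in V$ and $u\in R$ has residue $\bar p$. So $k,\bar n,\overline S,\bar p$ are data of the same kind as $F,n,S,p$.

\smallskip
\emph{Step 4: the signs descend to $\overline M$.} Let $h=f_1/f_2$, with polynomials $f_1,f_2\in M$, have $\mu$-residue $1$. We show that $h$ is positive at every $y$. Work in $\Omega_y$.

Suppose first that $\nu(t_2-t_1)\le\rho$. Choose $c$ of value $\rho$ such that $t_1+c$ lies in the closed interval between $t_1$ and $t_2$. By (\ref{intrinsic}) and Lemma \ref{gauss}(i), $h(t_1+qc)$ has residue $1$ for all but finitely many rational $q\in(0,1)$. It is then positive, and $h$ has constant sign on the interval.

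Suppose next that $\nu(t_2-t_1)>\rho$. Then $\nu(f(t_1)-f(t_2))>\mu(f)$ for $f\in S$. With (\ref{onS}) this gives $w_1=\mu$ on $S$, and hence on $M$. So $w_1(h-1)\ge\mu(f_1-f_2)-\mu(f_2)>0$, and again $h$ is positive.

Thus the signs on $M$ induce a homomorphism $\beta:\overline M\to G_Y$. Its values are even, by Step 2.

\smallskip
\emph{Step 5: representations in $k(z)$.} For each $i$ we construct a representation $\bar\pi_i$ in $k(z)$ that agrees with $\beta$ on $\overline M$ and sends $\bar p$ to $g^{\pi_1}d_i$.

Let $i$ be of type (I). Then $R$ lies in the valuation ring of $w_i$, and its elements of positive $\mu$-value have positive $w_i$-value. This gives a homomorphism from $k[z]$ to the residue field of $w_i$. It does not kill $\bar p$, because $w_i(u)=0$.

If this homomorphism is injective, let $\bar\pi_i$ be the restriction to $k(z)$ of the representation induced by $\pi_i$ in the residue field. Otherwise its kernel is generated by a monic irreducible $\psi$, and we obtain a representation in $k[z]/(\psi)$. Let $\bar\pi_i$ be its lift along the $\psi$-adic valuation, sending $\psi$ to $\beta(\psi)$ if $\psi\in\overline S$, and to $1$ otherwise. In both cases, if the residue of an element of $R$ is not in the kernel, then $\bar\pi_i$ gives this residue the signs that $\pi_i$ gives the element. By Step 3, $\bar\pi_i$ has the required values on $k^*$, on $\overline S$ and on $\bar p$.

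Let $i$ be of type (II). Define $\bar\pi_i$ by restricting $\bar\pi_1$ to $k$ and lifting along the $1/z$-adic valuation, sending $z$ to $\beta(z)$. We check its signs at a point $y$. In $\Omega_y$ we have $\nu(t_i-t_1)<\rho$, since $w_i(p)<\mu(p)$. Choose $c$ of value $\rho$ with the sign of $t_i-t_1$. For a nonzero polynomial $f$ and all sufficiently large positive units $q\in\Omega_y$, the element $f(t_1+qc)$ has value $\mu(f)$ and a fixed sign. These signs define an ordering $\sigma$ of $K$ that is compatible with $\mu$.

The points $t_1+qc$ lie between $t_1$ and $t_i$, so $\sigma$ agrees with $\pi_i(y)$ on $M$. The reduction of $p$ is not constant, so $|p(t_1+qc)|>|p(t_1)|$ for large $q$. As $p$ is monotone, $\sigma$ agrees with $\pi_i(y)$ on $p$ as well. The reduction of $\varphi$ is not constant, while those of the elements of $V$ are. So $|z|$ exceeds every element of $k$ in the residue ordering of $\sigma$. This residue ordering is therefore $\bar\pi_i(y)$, and it has the required signs.

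\smallskip
\emph{Step 6: conclusion.} All elements of $\overline M$ are even. So Case 1 or Case 2 applies to the $\bar\pi_i$ and the element $g^{\pi_1}d$. We obtain a representation in $k(z)$ that agrees with $\beta$ and sends $\bar p$ to $g^{\pi_1}d$. Lift it along $\mu$, using a set $B\subseteq M$ with its given signs. Every element of $M$ is a product of elements of $B$, a square, and a $\mu$-unit in $M$. So the lift agrees with the $\pi_i$ on $M$, and it sends $p=gu$ to $d$.
\end{proof}

For a representation $\pi$ of $Y$ in $K$, let $[\pi]$ be the compact set of representations that agree with $\pi$ on $M$. Call $y\in Y$ \emph{fixed} for $\pi$ if all members of $[\pi]$ give $p$ the same sign at $y$. By Theorem \ref{mixing}, the signs at the fixed points are the only constraints on the image of $p$. The next result allows us to spread such a constraint over a whole class.

\begin{theorem}\label{flip}
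If $y$ is fixed for $\pi$, then $0<\lambda_{\pi(y)}(p/u)<\infty$ for some $u\in M$.
\end{theorem}

\begin{proof}
Let $\Omega$ be the real closure of $K$ at $\pi(y)$, and let $\nu$ be the valuation of its real place. Suppose that $\nu(p)\notin\nu(M)$. We show that $y$ is not fixed.

Write $\tau$ for $t$ regarded as an element of $\Omega$. Let $\rho$ be the largest value of $\nu(\tau-\theta)$, where $\theta$ runs through the roots of $p$, and put $\mu=\nu_{\tau,\rho}$. Then $\mu(p)=\nu(p)$, and $p$ has a root in $\Delta(\tau,\rho)$.

No element of $S$ has a root in this disc. Otherwise take such an element $\varphi$ of least degree, and write $p=\sum g_j\varphi^j$ as in Lemma \ref{maclane}(i). We have $\nu(g_j)=\mu(g_j)$. If $\nu(\varphi)=\mu(\varphi)$, then $\nu(p)=\nu(g_j\varphi^j)$ for some $j$. If $\nu(\varphi)>\mu(\varphi)$, then $\nu(p)=\nu(g_0)$. Both contradict our assumption.

So $\nu(f^{(j)})+j\rho>\nu(f)$ for all polynomials $f\in M$ and all $j\ge1$. Taking $f=p'$ and applying Lemma \ref{gauss}(ii) to $p$, we see that $q=p/p'$ has value $\rho$. It follows that the elements
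$$a_{f,j}=\frac{q^jf^{(j)}}{j!\,f}\in K$$
are infinitesimal at $\pi(y)$, both for $f\in S$, $j\ge1$ and for $f=p$, $j\ge2$. Also $a_{p,1}=1$.

For a finite set $\Sigma\subseteq S$, put
$$c=2\Big(1+4^n\sum_{f\in\Sigma}\sum_{j=1}^n a_{f,j}^2\Big)^{-1},\qquad t'=t-cq .$$
In every ordering of $K$ we have $|c^ja_{f,j}|\le2^{j-1-n}$ for $f\in\Sigma$. So
$$f(t')/f(t)=1+\sum_{j=1}^n(-c)^ja_{f,j}>0\qquad(f\in\Sigma).$$
On the other hand $\lambda_{\pi(y)}(c)=2$, so $\lambda_{\pi(y)}(p(t')/p(t))=-1$.

Lift $\pi$ to $K(\varepsilon)$ along the $\varepsilon$-adic valuation, with $\varepsilon$ positive, and restrict it along the $F$-embedding $t\mapsto t'+\varepsilon$. The resulting representation agrees with $\pi$ on $F^*\cup\Sigma$ and gives $p$ the opposite sign at $y$. By compactness, some member of $[\pi]$ also gives $p$ the opposite sign at $y$.
\end{proof}

\section{The realization theorem}

Let $(X,G)$ be a Hausdorff P-space. Let $\alpha$ be a homomorphism from a subgroup of $F(t)^*$ to $G$, and let $\Sigma$ be a finite subset of its domain. We call $\alpha$ \emph{$(\Sigma,N)$-admissible} if every subspace $Y\subseteq X$ with $|Y|\le N$ has a representation $\pi$ in $F(t)$ such that $h^\pi=\alpha(h)|_Y$ for all $h\in\Sigma$.

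\begin{lemma}\label{key}
Let $F,S,p,M$ be as in Section 3. For every finite $\Sigma\subseteq M$ and every $N$ there are a finite $\Sigma'\subseteq M$ and an integer $N'$ such that every $(\Sigma',N')$-admissible $\alpha:M\to G$ extends to a $(\Sigma\cup\{p\},N)$-admissible homomorphism on the group generated by $M$ and $p$.
\end{lemma}

\begin{proof}
We first choose $\Sigma'$ and $N'$. Let $Y$ run through the finitely many P-spaces with at most $N$ points, up to isomorphism, and let $\pi$ be a representation of $Y$ in $F(t)$. Let $y$ be fixed for $\pi$, and put $\epsilon(\pi,y)=p^\pi(y)$.

The conclusion of Theorem \ref{flip} is an open condition on the representation. So there is a finite set $U(\pi,y)\subseteq M$, whose elements have sign $\epsilon(\pi,y)$ at $\pi(y)$, such that every $\pi'\in[\pi]$ satisfies
\begin{equation}\label{near}
0<\lambda_{\pi'(y)}(p/u)<\infty\quad\text{for some } u\in U(\pi,y).
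\end{equation}
By compactness there is a finite set $\Sigma_\pi\subseteq M$, containing $\Sigma$ and all the $U(\pi,y)$, such that (\ref{near}) holds for all fixed $y$ whenever $\pi'$ agrees with $\pi$ on $\Sigma_\pi$.

By compactness again, we can select finitely many $\pi$, which we call \emph{models}, such that every representation of each $Y$ agrees on $\Sigma_\pi$ with some model $\pi$. Let $\Sigma'$ be the union of the sets $\Sigma_\pi$ of the models. Let $m$ be the number of pairs $(\pi,y)$ with $\pi$ a model and $y$ fixed for $\pi$. Put $N_0=N(m,|\Sigma'|)$, as in Lemma \ref{lgp}, and $N'=2^{N_0(N+1)}$.

Now let $\alpha$ be $(\Sigma',N')$-admissible. An \emph{occurrence} of a model $\pi$ on $Y$ is a morphism $\iota:Y\to X$ that preserves $\approx$ and satisfies $\alpha(h)\circ\iota=h^\pi$ for $h\in\Sigma_\pi$. The occurrences form a closed subset of $X^Y$. So the saturation $Z(\pi,y)$ of the set of all points $\iota(y)$ is closed. For each of the $m$ pairs we impose the condition
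\begin{equation}\label{prescribe}
d=\epsilon(\pi,y)\quad\text{on}\quad Z(\pi,y)\cap\bigcap_{u\in U(\pi,y)}H\big(\epsilon(\pi,y)\alpha(u)\big).
\end{equation}

\smallskip
Claim: some $d\in G$ satisfies (\ref{prescribe}). By Lemma \ref{lgp} it suffices to consider $N_0$ of the pointwise conditions. Each involves a pair $(\pi,y)$, an occurrence $\iota$ and a point $x\approx\iota(y)$. These points $x$ and the images of these occurrences generate a subspace with at most $N'$ points. It has a representation $\sigma$ that agrees with $\alpha$ on $\Sigma'$.

For each of the $N_0$ conditions, $\sigma\circ\iota$ agrees with $\pi$ on $\Sigma_\pi$, so it satisfies (\ref{near}) for some $u$. Since $\sigma(x)$ and $\sigma(\iota(y))$ have the same real place, we get $p^\sigma(x)=\alpha(u)(x)=\epsilon(\pi,y)$. So any element of $G$ that restricts to $p^\sigma$ satisfies the $N_0$ conditions. This proves the claim.

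\smallskip
Put $\alpha(p)=d$, and let $Y\subseteq X$ be a subspace with $|Y|\le N$. Since $\alpha$ is $(\Sigma',N')$-admissible, the inclusion of $Y$ is an occurrence of some model $\pi$. By (\ref{prescribe}), $d(y)=p^\pi(y)$ at every fixed point $y$. At the other points both signs of $p$ occur in $[\pi]$. By Theorem \ref{mixing}, some member of $[\pi]$ sends $p$ to $d|_Y$. It agrees with $\alpha$ on $\Sigma\cup\{p\}$.
\end{proof}

A representation of $X$ in a field $k$ is the same thing as a homomorphism $\alpha:k^*\to G$ such that
\begin{equation}\label{rep}
\alpha(-1)=-1,\qquad 1\in D(\alpha(f),\alpha(1-f)),\qquad \alpha(1-f^2)\perp\alpha(f^2-4)
\end{equation}
whenever the arguments are nonzero. The first two conditions say that every $x\in X$ defines an ordering. The third says that equivalent points have the same real place. Indeed, if $\lambda_\sigma(g)$ is finite and differs from $\lambda_\tau(g)$, then some $f\in\Q g+\Q$ has $|f|<1$ at $\sigma$ and $|f|>2$ at $\tau$.

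By Theorem \ref{axioms}, an elementary extension of $(G,\perp)$ again comes from a Hausdorff P-space.

\begin{lemma}\label{variable}
Let $\alpha:F^*\to G$ satisfy (\ref{rep}), and let $a,b\in G$ with $1\in D(a,b)$. There are an elementary extension $(G',\perp)$ of $(G,\perp)$ and an extension $\alpha':F(t)^*\to G'$ of $\alpha$ that satisfies (\ref{rep}) and
\begin{equation}\label{witness}
\alpha'(t)=a,\qquad\alpha'(1-t)=b,\qquad \alpha'(1+t)=1\ \text{ if } -a\perp-b .
\end{equation}
\end{lemma}

\begin{proof}
Well-order the monic irreducibles of $F[t]$ so that the degree never decreases. Begin with $t$ and $t-1$, followed by $t+1$ if $-a\perp-b$. Let $\alpha_0$ be the homomorphism given by $\alpha$ and (\ref{witness}) on the group generated by $F^*$ and these two or three polynomials.

Let $S$ be an initial segment that contains them, and let $M$ be generated by $F^*$ and $S$. We claim that for every finite $\Sigma\subseteq M$ and every $N$, the map $\alpha_0$ has a $(\Sigma,N)$-admissible extension to $M$. We use transfinite induction on $S$. The first case is Lemma \ref{start}, and the successor step is Lemma \ref{key}. At a limit step $\Sigma$ lies in an earlier group, and we extend arbitrarily from that group.

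So for each finite $\Sigma\subseteq F(t)^*$ there is a $(\Sigma,2)$-admissible extension $\alpha_\Sigma:F(t)^*\to G$ of $\alpha_0$. An instance of (\ref{rep}) can be checked on subspaces with at most two points. It therefore holds for $\alpha_\Sigma$ as soon as $\Sigma$ contains its arguments. Take an ultrafilter on the set of all $\Sigma$ that contains $\{\Sigma:f\in\Sigma\}$ for every $f$. Let $(G',\perp)$ be the ultrapower, and let $\alpha'(f)$ be the class of $(\alpha_\Sigma(f))_\Sigma$.
\end{proof}

\begin{theorem}\label{main}
Let $(X,G)$ be a space of orderings with a Hausdorff P-structure. There are a purely transcendental extension $K$ of $\Q$, a preordering $T$ of $K$, and an elementary embedding
$$(G,\perp)\longrightarrow(G_T,\perp),$$
where the relation on $G_T$ comes from the real places of $K$.
\end{theorem}

\begin{proof}
Start with the sign homomorphism $\Q^*\to G$. Apply Lemma \ref{variable} in turn to all pairs $a,b\in G$ with $1\in D(a,b)$, taking unions at limit stages. Do the same for the resulting group, and repeat this countably many times. By the elementary chain theorem we obtain an elementary extension $(G',\perp)$, with space $X'$, and a homomorphism $\alpha':K^*\to G'$ that satisfies (\ref{rep}). For all $a,b\in G'$ with $1\in D(a,b)$, some $t\in K$ satisfies (\ref{witness}).

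Taking $b=1$ shows that $\alpha'$ is onto. The set $T=\ker\alpha'\cup\{0\}$ is the intersection of the orderings defined by the points of $X'$. So $T$ is a preordering, $G_T\cong G'$, and $X'\subseteq X_T$.

Let $\sigma\in X_T$, regarded as a character of $G'$. Suppose that $\sigma(a)=\sigma(b)=1$ and $c\in D(a,b)$. Then $1\in D(ac,bc)$, so $\alpha'(t)=ac$ and $\alpha'(1-t)=bc$ for some $t$. As $t$ and $1-t$ cannot both be negative, $\sigma(c)=1$. So the kernel of $\sigma$ is closed under $D$ and does not contain $-1$. By the axioms for spaces of orderings, $\sigma\in X'$. Thus $X'=X_T$.

By (\ref{rep}), equivalent points have the same real place. If $x\not\approx y$, then by (\ref{inverse}) there are $a,b$ with $-a\perp-b$ and $a(x)=b(y)=-1$. Here $1\in D(a,b)$, so we may take $t$ as in (\ref{witness}). Then $-1<t<0$ at $x$ and $t>1$ at $y$. So the real places of $x$ and $y$ differ.
\end{proof}

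\begin{cor}\label{complete}
A first-order sentence holds in $(G_T,\perp)$ for every preordered field if and only if it follows from the axioms for spaces of orderings and {\rm (A1)--(A4)}.
\end{cor}

\begin{proof}
Combine Theorems \ref{axioms} and \ref{main}.
\end{proof}

\begin{cor}\label{ultra}
For a space of orderings $(X,G)$ the following are equivalent:
\begin{enumerate}
\item $(X,G)$ is elementarily equivalent to a realizable space.
\item Some ultrapower of $(X,G)$ is realizable.
\item Some ultrapower of $(X,G)$ has a Hausdorff P-structure.
\end{enumerate}
\end{cor}

\begin{proof}
(1) $\Rightarrow$ (2) follows from the Keisler--Shelah theorem \cite{CK}, because an ultrapower of $G_T$ is the group of the corresponding ultrapower of $(K,T)$. For (2) $\Rightarrow$ (3), use real places. (3) $\Rightarrow$ (1) is Theorem \ref{main}.
\end{proof}

\section{Lam's Open Problem B and noncommutative examples}

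Let $k_*(G)$ be the graded $\Z/2\Z$-algebra with generators $l(a)$, $a\in G$, of degree one, subject to $l(ab)=l(a)+l(b)$, and to $l(a)l(b)=0$ whenever $1\in D(a,b)$. Sending $l(a)$ to $(1,-a)$ defines surjections $k_n(G)\to I^n(X,G)/I^{n+1}(X,G)$. Milnor's conjecture for $(X,G)$ states that they are bijective.

\begin{theorem}\label{lam}
Suppose that $(X,G)$ has a Hausdorff P-structure. Then for every $n$:
\begin{enumerate}
\item a form lies in $I^n(X,G)$ if and only if all its signatures are divisible by $2^n$;
\item the map $k_n(G)\to I^n(X,G)/I^{n+1}(X,G)$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the composite
$$k_n(G)\longrightarrow I^n(X,G)/I^{n+1}(X,G)\longrightarrow\operatorname{Cont}(X,\Z/2\Z),$$
where the second map is $2^{-n}\sgn$ modulo $2$. It sends $l(a_1)\cdots l(a_n)$ to the characteristic function of $\bigcap_i H(-a_i)$. It suffices to show that the composite is injective. Both maps are then injective, and (1) follows by induction on $n$.

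For a realizable space $(X_T,G_T)$ this is known \cite{DM3}, and we recall the argument. We use two results of \cite{OVV}: the ring $K^M_*(K)/2$ is the graded Witt ring of $K$, and the annihilator of a nonzero symbol in it is generated in degree one.

Let $\xi\in K_n^M(K)/2$ vanish as a function on $X_T$. By compactness, $\xi\, l(-t_1)\cdots l(-t_m)$ vanishes on $X_K$ for some $t_i\in T^*$. By the first result and Pfister's local-global principle, this product is killed by a power of $l(-1)$. So, after adding some $t_i=1$, we may assume that it is zero. By the second result, $\xi$ lies in the ideal generated by elements $l(u)$ with $l(u)l(-t_1)\cdots l(-t_m)=0$. Such a $u$ is positive on $X_T$. Hence $\xi$ maps to zero in $k_n(G_T)$.

In general, embed $G$ in $G_T$ by Theorem \ref{main}, and let $\xi\in k_n(G)$ vanish on $X$. Points of $X_T$ restrict to points of $X$, so $\xi$ vanishes on $X_T$. Hence $\xi=0$ in $k_n(G_T)$. This is a consequence of finitely many defining relations, which involve finitely many elements of $G_T$. Since the embedding is elementary, there are elements of $G$ with the same relations to one another and to the entries of $\xi$. So $\xi=0$ in $k_n(G)$.
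\end{proof}

\begin{example}\label{domains}
Let $A$ be a ring with $1$ and without zero divisors, not necessarily commutative. Let $X_A$ be the set of total orders of the ring $A$, which we assume to be nonempty. Let $G_A$ be the group of sign functions of the nonzero elements. Then $(X_A,G_A)$ is a space of orderings; see \cite{C3} for skew fields and \cite{LMZ} in general. Real places for such rings were introduced by Marshall and Zhang \cite{MZ}. We check that they define a Hausdorff P-structure.

For $x\in X_A$ and nonzero $a,b\in A$, the signs of the elements $(na-mb)b$, where $m,n\in\Z$ and $n>0$, locate the ratio of $a$ to $b$ among the rationals $m/n$. This defines a point $\lambda_x(a,b)$ of the circle $\R\cup\{\infty\}$, which depends continuously on $x$. Put $x\approx y$ if $\lambda_x=\lambda_y$. This is a closed equivalence relation. For a commutative field it is the usual one.

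For (P1), let $x\approx y\approx z$ and $\sigma=xyz$. Let $r$ be the common value of the three real places at $(a,b)$, and suppose that $\sigma(a)=\sigma(b)=1$. If $r=\infty$, then $a+b$ has the sign of $a$ at $x,y,z$. If $r=0$, it has the sign of $b$. Otherwise $ab$ has the sign of $r$ at all three points, so $r>0$, and $a+b$ has the sign of $a$. In every case $\sigma(a+b)=1$, so $\sigma\in X_A$. For arbitrary $a,b$ with $r$ finite and for $m/n\ne r$, the element $(na-mb)b$ has the same sign at $x,y,z$, and hence at $\sigma$. So $\lambda_\sigma(a,b)=r$. If $r=\infty$, we interchange $a$ and $b$. Thus $\sigma\approx x$.

For (P2), suppose that $x_1\not\approx x_j$ for $j=2,3,4$. Take integral linear combinations of a pair on which $\lambda_{x_1}$ and $\lambda_{x_j}$ differ. This gives $u_j,v_j$ with $2|u_j|<|v_j|$ at $x_1$ and $|u_j|>|v_j|$ at $x_j$. The element
$$v_2^2v_3^2v_4^2-u_2^2v_3^2v_4^2-v_2^2u_3^2v_4^2-v_2^2v_3^2u_4^2$$
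is positive at $x_1$ and negative at $x_2,x_3,x_4$. So $x_1x_2x_3x_4\ne1$.
\end{example}

\begin{cor}
Let $(X,G)$ be a subspace of the space of orderings of a skew field, or of any ring without zero divisors. Then $(X,G)$ embeds elementarily in the space of a preordered commutative field. Lam's Open Problem B and Milnor's conjecture have a positive answer for $(X,G)$.
\end{cor}

\begin{proof}
Apply Theorems \ref{main} and \ref{lam} to Example \ref{domains}.
\end{proof}

\begin{rem}
Theorem \ref{lam} also restricts the search for counterexamples proposed in \cite{GM}. Let $(X_0,G_0)$ be a quotient space of a Hausdorff P-space $(X,G)$. Suppose that, whenever $x$ is equivalent to none of $y_1,y_2,y_3$, some element of $G_0$ separates $x$ from these three points. Then $\approx$ descends to a closed equivalence relation on $X_0$. It inherits (P1), and it satisfies (P2) by hypothesis. So (\ref{lamB}) holds for $(X_0,G_0)$, whatever its index and its stability index.
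\end{rem}

\section{Appendix: Gauss valuations}

Let $\Omega$ be a real closed field with a compatible valuation $\nu$, extended to $\Omega(\sqrt{-1})$. Nonzero integers are units. For $a\in\Omega(\sqrt{-1})$ and $\rho\in\nu\Omega^*$, put
$$\Delta(a,\rho)=\{\alpha\in\Omega(\sqrt{-1}):\nu(\alpha-a)\ge\rho\},\qquad \nu_{a,\rho}(f)=\min_{j\ge0}\big(\nu f^{(j)}(a)+j\rho\big).$$
Choose $c\in\Omega$ of value $\rho$. Then $\nu_{a,\rho}$ is the Gauss valuation in the variable $(t-a)/c$. Its value on $t-\alpha$ is $\min(\rho,\nu(a-\alpha))$, so it depends only on the disc $\Delta=\Delta(a,\rho)$.

For $f\neq0$, the polynomial $f(a+cs)$ in $s$ is a constant of value $\nu_{a,\rho}(f)$ times a polynomial with integral coefficients and nonzero residue. We call this residue the \emph{reduction} of $f$. It is defined up to a constant factor.

\begin{lemma}\label{gauss}
Let $f$ be a nonzero polynomial.

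(i) For $\alpha\in\Delta$ we have $\nu f(\alpha)\ge\nu_{a,\rho}(f)$. Equality holds for $\alpha=a+qc$ unless the residue of $q$ is a root of the reduction of $f$.

(ii) The polynomial $f$ has a root in $\Delta$ if and only if its reduction is not constant, that is, if and only if the minimum above is attained at some $j\ge1$. If it has no root in $\Delta$, then $\nu_{a,\rho}(f-f(\alpha))>\nu_{a,\rho}(f)$ for every $\alpha\in\Delta$.

(iii) If $a,b\in\Omega$, $\nu(b-a)=\rho$, and $f\in\Omega[t]$ is monotone between $a$ and $b$, then $\nu_{a,\rho}(f)=\min(\nu f(a),\nu f(b))$.
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow by writing $f$ as a product of linear factors. In (iii), part (i) gives a point between $a$ and $b$ at which $f$ has value $\nu_{a,\rho}(f)$. At this point $|f|\le\max(|f(a)|,|f(b)|)$. This proves the inequality $\ge$, and the other one is (i).
\end{proof}

The last lemma is part of MacLane's theory of key polynomials \cite{Mac}.

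\begin{lemma}\label{maclane}
Let $F$ be a subfield of $\Omega$, and let $\mu$ be the restriction of $\nu_{a,\rho}$ to $F(t)$. Let $\varphi\in F[t]$ be monic, of least degree $m$ among the nonzero polynomials over $F$ with a root in $\Delta$. Let $V$ be the set of nonzero polynomials over $F$ of degree less than $m$.

(i) If $g_j\in V\cup\{0\}$, then $\mu(\sum g_j\varphi^j)=\min_j\mu(g_j\varphi^j)$.

Suppose moreover that $\rho$ lies in the divisible hull of $\nu F^*$. Then $\mu(V)$ is a group, and $\mu(\varphi)$ has finite order $e$ modulo this group. Choose $g_*\in V$ with $\mu(g_*\varphi^e)=0$, and let $z$ be the residue of $g_*\varphi^e$. Let $R$ be the ring of all fractions $f/g$ with $\mu(f/g)\ge0$, where $f\in F[t]$ and $g$ is a product of elements of $V$.

(ii) The residues of the units in $V$ form, together with $0$, a field $k$, and $z$ is transcendental over $k$. The residue field of $\mu$ is $k(z)$, and $R$ maps onto $k[z]$.

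(iii) Every nonzero $f\in F[t]$ can be written as $g\varphi^ju$, where $g\in V$, $j\ge0$, and $u$ is a unit whose residue is a monic polynomial $\bar f\in k[z]$ with $jm+em\deg\bar f\le\deg f$.

(iv) Every nonzero polynomial of degree $l$ in $k[z]$ is the residue of a product $gf$, where $g\in V$ and $f\in F[t]$ is monic of degree $eml$.
\end{lemma}

\begin{proof}
The reductions of the nonzero terms $g_j\varphi^j$ have distinct degrees, so these terms cannot cancel. This proves (i).

Let $\alpha\in\Delta$ be a root of $\varphi$. The polynomial $\varphi$ is irreducible, so $g\mapsto g(\alpha)$ is a bijection $V\to F(\alpha)^*$. By Lemma \ref{gauss}(ii), $g/g(\alpha)$ has residue $1$ under $\nu_{a,\rho}$. So every product or quotient of elements of $V$ is an element of $V$ times a unit with residue $1$. Moreover $\mu(V)=\nu F(\alpha)^*$, and $k$ is the residue field of $F(\alpha)$. Since $\mu(\varphi)=\nu_{\alpha,\rho}(\varphi)$ lies in the divisible hull of $\nu F^*$, the order $e$ is finite. By (i), $z$ is transcendental over $k$.

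Write $f=\sum g_i\varphi^i$. The exponents of the terms of least value are congruent modulo $e$. Let $j$ be the smallest of them. Dividing $f$ by $\varphi^j$ and by a suitable $g\in V$ gives (iii). It follows that the residue field is $k(z)$. The same expansion shows that $R$ maps into $k[z]$. For (iv), take $f=\varphi^{el}+\sum_{i<l}g_i\varphi^{ei}$, and choose $g$ and the $g_i\in V\cup\{0\}$ so that the terms of $gf$ have the prescribed residues. This also shows that $R$ maps onto $k[z]$.
\end{proof}

\end{document}
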